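\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\def\part#1{\bigbreak\noindent{\textbf{\boldmath #1}}\nobreak\smallskip\nobreak}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\itb}{\bfseries\itshape\boldmath}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\inter}{int}
\begin{document}

\title[Unlinking the Borromean rings without resistivity]{Unlinking the Borromean rings without resistivity:\\ helicity and the frozen-in law\\ just below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

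\begin{abstract}
A Lipschitz flow of a perfectly conducting fluid preserves the topology of the magnetic field that it carries. We show that just below Lipschitz regularity, helicity is all that survives. For any $\alpha<1$ and $p<\infty$, two smooth nowhere vanishing divergence-free fields on the $3$-sphere are joined by a solution of the ideal induction equation, with field in $C^\alpha$ and velocity in $C^\alpha\cap W^{1,p}$, if and only if they have the same helicity. The solution is uniquely determined by the velocity and the initial field, and it satisfies the equations of ideal magnetohydrodynamics with a $C^\alpha$ force.

For fields of finite energy, a velocity with any modulus of continuity that fails Osgood's condition is enough to change the topology. In particular, Borromean flux tubes can be undone, and Milnor's triple linking number is not conserved. We also find the exact Sobolev exponents at which helicity itself is lost.
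\end{abstract}

\maketitle

\section{Introduction}

Three tubes of magnetic flux in the shape of the Borromean rings have no pairwise linking. What holds them together is Milnor's triple linking number \cite{Milnor}. DeTurck, Gluck, Komendarczyk, Melvin, Shonkwiler and Vela-Vick \cite{DGKMSV} wrote this number as the helicity of an auxiliary field on the $3$-torus. They were motivated by the search, proposed by Arnold and Khesin \cite{AK}, for a hierarchy of ``higher helicities'' which would constrain a magnetic field when its ordinary helicity vanishes.

Every invariant of this kind owes its conservation to the {\itb frozen-in law} \cite{Alfven}. If a field $B$ is carried by a smooth incompressible velocity $u$ according to the ideal induction equation
\begin{equation}\label{eq:ind}
\partial_tB=\curl(u\times B),\qquad \dv u=\dv B=0,
\end{equation}
then $B(t)$ is the push-forward of $B(0)$ by the flow of $u$. The {\itb helicity} $\Hel(B)=\int\curl^{-1}\!B\cdot B$ is known to be conserved under much weaker hypotheses than these. It is natural to ask how much of the remaining topology shares this robustness.

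For nowhere vanishing fields, our answer is that none of it does, even when $u$ and $B$ are as close to Lipschitz as the H\"older scale allows. We first fix the classes of solutions, then state the results, and then describe earlier work.

\part{Three classes of evolutions}

Write $C_tX$ for the continuous maps from $[0,1]$ to a space $X$ of fields on the round $3$-sphere. An {\itb evolution} is a distributional solution $(u,B)$ of \eqref{eq:ind} with $u(0)=u(1)=0$. It {\itb joins} $B(0)$ to $B(1)$. Throughout, $1<p,q<\infty$.

A {\itb $(p,q)$-evolution}, where $1/p+1/q<1$, has $u\in C_tW^{1,p}$ and $B\in C_tL^q$. In this class $B$ is determined by $u$ and $B(0)$, as we recall in Section~\ref{sec:C}.

A {\itb H\"older evolution} of type $(\alpha,p)$, where $0<\alpha<1$, has $u\in C_tW^{1,p}$ and
\begin{equation}\label{eq:five}
u,\quad B,\quad \partial_tu,\quad \dv(u\otimes u),\quad \dv(B\otimes B)\ \in\ C_tC^\alpha,
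\end{equation}
with $\partial_tu=0$ at $t=0,1$. It therefore satisfies the momentum equation of ideal magnetohydrodynamics,
$$
\partial_tu+\dv(u\otimes u-B\otimes B)+\nabla P=f,
$$
with $P=0$ and a force $f\in C_tC^\alpha$.

For the third class, let $\omega$ be an increasing concave modulus of continuity that fails Osgood's condition, so that $\int_0^1 dr/\omega(r)<\infty$. An example is $r\log^{1+\epsilon}(1/r)$ for small $r$. An {\itb almost classical evolution} of type $(\omega,q)$ is smooth except at finitely many times, has $B\in C_tL^q$ and $u\in C_tW^{1,p}$ for \emph{every} $p<\infty$, and has $u(t,\cdot)$ continuous with modulus $C\omega$, uniformly in $t$.

\part{Statement of results}

In the three theorems, $B_0$ and $B_1$ are smooth, nowhere vanishing, divergence-free fields on $S^3$.

\begin{theorem}\label{thm:A}
For every $\alpha<1$ and $p<\infty$, the fields $B_0$ and $B_1$ are joined by a H\"older evolution of type $(\alpha,p)$ if and only if $\Hel(B_0)=\Hel(B_1)$.
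\end{theorem}

The range of $\alpha$ is optimal, since the frozen-in law holds for Lipschitz velocities. If the field is allowed to be unbounded, the velocity can be brought closer still to Lipschitz.

\begin{theorem}\label{thm:B}
Suppose that $B_0$ and $B_1$ have the same helicity and are homotopic as nowhere vanishing vector fields. Then for every $q<3$ and every $\omega$ as above, they are joined by an almost classical evolution of type $(\omega,q)$.
\end{theorem}

The third theorem settles the question for all $(p,q)$-evolutions.

\begin{theorem}\label{thm:C}
Let $1/p+1/q<1$. If $3/p+6/q\le4$, then $B_0$ and $B_1$ are joined by a $(p,q)$-evolution if and only if they have the same helicity. If $3/p+6/q>4$, then they are always joined by one.
\end{theorem}

The construction is local, and so it also applies to fields which vanish elsewhere.

\begin{maincor}\label{cor:D}
\textup{(a)} There is a smooth divergence-free field on $S^3$ containing three tubes of closed lines that form the Borromean rings, which is joined to a smooth field all of whose lines are parallel unlinked circles. The evolution may be H\"older of any type, or almost classical of any type with $q<3$.

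\textup{(b)} A smooth nowhere vanishing field of zero helicity is joined by H\"older evolutions to fields of arbitrarily small energy.

\textup{(c)} A continuous function on the divergence-free $L^2$ fields that is invariant under smooth volume-preserving isotopies takes equal values on the two fields in \textup{(a)}, and on any two fields as in Theorem~\ref{thm:B}.
\end{maincor}

Thus no higher helicity that distinguishes the two fields in (a) can be continuous on the space of fields of finite energy.

The idea of the proof is to make one reconnection out of smaller copies of itself. Inside a flow box, a reconnection changes the way in which the lines connect the two ends, by an area-preserving map $\phi$ of the cross-section. We find a nontrivial $\phi$ that is a product of only $O(M)$ copies of itself, each shrunk to area $1/M$. A smooth flow gathers these copies into tiny cubes, where the process is repeated. Because there are so few copies, the iteration converges in strong norms. Banyaga's simplicity theorem then turns this single reconnection into all those that preserve helicity.

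Section~\ref{sec:braid} sets up fields in a box, and Section~\ref{sec:self} carries out the iteration. Section~\ref{sec:conveyor} contains the planar construction behind the choice of $\phi$. These are combined in Section~\ref{sec:local} into a local theorem, from which Theorems~\ref{thm:A} and~\ref{thm:B} follow in Section~\ref{sec:AB} and Theorem~\ref{thm:C} in Section~\ref{sec:C}.

\part{Background and Motivation}

{\bf Higher helicities.} For smooth flows, knotting and linking bound the energy from below even when the helicity vanishes \cite{FH}. On the other hand, helicity is the only invariant with a sufficiently regular derivative \cite{EPT}. Taylor \cite{Taylor} proposed that total helicity is the one constraint left on a turbulent plasma, and Faraco and Lindberg \cite{FL} proved that it does survive in the ideal limit. Theorem~\ref{thm:A} shows that a very small loss of regularity removes the other constraints, with no resistivity at all.

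{\bf Rough solutions.} Eyink and Aluie \cite{EA} argued that singular fields can violate the frozen-in law. Convex integration gives weak solutions of the unforced equations that change helicity \cite{BBV,FLS}, and H\"older solutions with exponents below $1/3$ \cite{GS}. Reconnection has also been exhibited in the presence of resistivity \cite{CCL} or electron inertia \cite{CH}. Our solutions need a force, but they are far more regular than those of convex integration, and both of their end states are prescribed.

{\bf Transport theory.} Scalars carried by a divergence-free Sobolev velocity are frozen in, by the theory of DiPerna and Lions \cite{DL}. For currents, and so for magnetic fields, the frozen-in law is known when the velocity is Lipschitz \cite{BDR,Bonicatto}. The related question of whether two rough fields with vanishing bracket have commuting flows is studied in \cite{CT,RST,RZ,BT}, where there are counterexamples at low regularity. Our theorems show that field lines are not frozen in for any finite Sobolev exponent.

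{\bf Methods.} Self-similar constructions are a familiar source of examples in transport theory; see \cite{ACM}. Counting the small discs needed to fragment an area-preserving map goes back to Le Roux \cite{LeRoux}. We also use the displacement trick for commutators, in the form given in \cite{BIP}, and the identification of the Calabi invariant with helicity \cite{GG}.

We do not treat general fields with zeros, nor the unforced equations, and we make no claim about the existence of higher helicities for smooth flows.

\section{Braided fields}\label{sec:braid}

Let $D=(0,1)^2$ and $Q=[0,1]^3$. We write points of $\R\times D$ as $(x,w)$, with $w=(y,z)$, and let $\e=\partial_x$. Let $\G$ be the group of compactly supported area-preserving diffeomorphisms of $D$.

We use the following standard consequences of Moser's theorem \cite{Moser}, the disc theorem, and the theorems of Smale \cite{Smale} and Cerf \cite{Cerf}. Here $U$ is an open ball or cube of dimension $2$ or $3$.
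\begin{enumerate}
\item[(M1)] Two volume forms on $U$ that agree off a compact set and have the same integral differ by a compactly supported diffeomorphism.
\item[(M2)] An embedding into $U$ of finitely many disjoint closed balls or cubes of $U$, preserving volume and orientation, extends to a compactly supported volume-preserving diffeomorphism of $U$.
\item[(M3)] Every such diffeomorphism of $U$ is the time-one map of a smooth, compactly supported, time-dependent divergence-free field.
\end{enumerate}

\part{Flow boxes and insertion}

A {\itb flow box} for a smooth divergence-free field $B$ is an orientation-preserving embedding $\iota$ of $Q$, with constant Jacobian, such that $B=\ell^{-1}\iota_*\e$ on its image for some $\ell>0$. We call $\ell$ its {\itb duration}. Its {\itb flux} is its volume divided by $\ell$. Every point where $B\neq0$ is interior to a flow box: take area-preserving coordinates for the flux form on a small transversal, and flow.

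Let $S$ be a smooth divergence-free field equal to $\e$ off a compact subset of $\inter Q$. To {\itb insert} $S$ in the box is to replace $B$ there by $\ell^{-1}\iota_*S$. Write $S=\e+\curl A$ with $A$ compactly supported in $\inter Q$, and put
$$
h(S)=\int_Q(2A\cdot\e+A\cdot\curl A).
$$
Inserting $S$ in a box of flux $\Phi$ raises the helicity by $\Phi^2h(S)$.

An evolution in $Q$ will always have $u$ and $B-\e$ supported in a compact subset of $\inter Q$. Such an evolution can be transplanted to any flow box as $(\iota_*u,\ell^{-1}\iota_*B)$. Each of our three classes is preserved by this operation. For \eqref{eq:five}, note that a change of coordinates adds to $\dv(B\otimes B)$ only a smooth quadratic expression in $B$, and likewise for $u$. Each class is also preserved by time reversal and by concatenation. When a class has been fixed, we write $B\sim B'$ if $B$ and $B'$ are joined in it.

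\part{The scattering map}

A smooth divergence-free field $B$ on $\R\times D$ is {\itb braided of length $L$} if it equals $\e$ off a compact subset of $(0,L)\times D$ and all of its lines run from $x=-\infty$ to $x=+\infty$. The length is $1$ unless stated otherwise.

Let $F_B(t,w)$ be the orbit that equals $(t,w)$ for $t\le0$. Then $F_B$ is a volume-preserving diffeomorphism of $\R\times D$, and for large $t$ it agrees with the {\itb scattering map}
$$
(t,w)\longmapsto(t-\eta(w),\psi(w)).
$$
Here $\psi\in\G$ is the {\itb holonomy} and $\eta\in C_c^\infty(D)$ is the {\itb delay}. Maps of this form make up a group, which contains $\G$ as the elements with no delay. Placing one braided field downstream of another composes their scattering maps.

By (M3), each $\psi\in\G$ is generated by a compactly supported Hamiltonian $k(x,w)$, $0<x<1$. Its {\itb suspension} $S_\psi=\e+\curl(k\e)$ is braided, with holonomy $\psi$ and no delay. The {\itb Calabi invariant} $\Cal\psi=\int_Qk$ is a homomorphism from $\G$ onto $\R$. Banyaga's theorem \cite{Banyaga} says that its kernel is a simple group.

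\begin{lemma}\label{lem:scatter}
\textup{(a)} Braided fields of length $L$ with the same scattering map are joined by a smooth evolution supported in $(0,L)\times D$.

\textup{(b)} A pair $(\psi,\eta)$ comes from a braided field of length $L$ if and only if $\int\eta=0$ and $\eta>-L$.

\textup{(c)} A braided field $B$ with holonomy $\psi$ has $h(B)=2\Cal\psi$.
\end{lemma}

\begin{proof}
(a) The map $F_{B'}F_B^{-1}$ preserves volume, takes $B$ to $B'$, and is compactly supported in $(0,L)\times D$. Apply (M3).

(b) The time taken to cross the box is $L+\eta$. It is positive, and its integral is the volume $L$. Conversely, let $S$ be a suspension of $\psi$ of length $L$. In the coordinates $F_S$, put $\rho=1+\beta(t)\eta(w)$, where $\beta\ge0$ is supported in $(0,L)$, has integral $1$, and is flat enough that $\rho>0$. The field $S/\rho$ preserves $\rho\,d\mathrm{vol}$ and has delay $\eta$. Now apply (M1).

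(c) For a suspension this is immediate from $A=k\e$. In general, reparametrizing along the lines in (a) gives a compactly supported diffeomorphism that takes the flux $2$-form of $B$ to that of $S_\psi$. Helicity depends only on this form, and is invariant under such diffeomorphisms.
\end{proof}

\section{The self-similar construction}\label{sec:self}

Fix a smooth divergence-free field $S$ equal to $\e$ off a compact subset of $\inter Q$. A {\itb round} with parameters $(N,M,\ell)$ is the insertion of $S$ into at most $N$ disjoint flow boxes in $\inter Q$, each of flux $1/M$ and duration $\ell\le1$. The reverse operation also counts as a round. A {\itb recipe} for $S$ is a finite chain leading from $\e$ to $S$, made up of $R$ rounds with the same parameters and of evolutions in $Q$, which we call its {\itb phases}. Put
$$
\lambda=(\ell/M)^{1/3},\qquad \kappa=\lambda/\ell=\frac1{M\lambda^2},\qquad v=N\lambda^3 .
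$$

\begin{proposition}\label{prop:self}
Suppose that $S$ has a recipe with $v\le1/1000$ and $RN\lambda^2<M$.
\begin{enumerate}
\item[(a)] If the phases are $(p,q)$-evolutions, $2Rv^{1/p}<1$ and $\kappa v^{1/q}<1$, then a $(p,q)$-evolution in $Q$ joins $\e$ to $S$.
\item[(b)] If the phases are H\"older of type $(\alpha,p)$, $2Rv^{1/p}<1$ and $2\lambda^{1-\alpha}\max(4R^2,\ell^{-2})<1$, then a H\"older evolution of that type joins $\e$ to $S$.
\item[(c)] If the phases are smooth, the only round is an insertion, and $\kappa v^{1/q}<1$, then for every $\omega$ an almost classical evolution of type $(\omega,q)$ joins $\e$ to $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each box has volume $\lambda^3$, and $N$ disjoint cubes of side $\lambda$ fit inside $Q$. By (M2) and (M3) we may add smooth phases before and after each round so that its boxes have the form $\xi\mapsto c_j+\lambda\xi$. In these cubes the round replaces $\kappa\e$ by $\kappa S((\,\cdot-c_j)/\lambda)$, or the reverse.

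(a) Divide $[0,1]$ into intervals for the steps of the recipe, giving each round length $\theta=1/2R$. Consider paths $(u,B)$ of divergence-free fields from $(0,\e)$ to $(0,S)$, with $u$ and $B-\e$ supported in $Q$. They need not solve \eqref{eq:ind}. From such a path define a new one, $\mathcal T(u,B)$, as follows. During the phases, follow the recipe. During a round that starts at time $t_0$, keep everything at rest outside the cubes, and in the $j$-th cube use
\begin{equation}\label{eq:scale}
\frac\lambda\theta\,u\Big(\frac{t-t_0}\theta,\frac{\xi-c_j}\lambda\Big)\qquad\text{and}\qquad
\kappa\,B\Big(\frac{t-t_0}\theta,\frac{\xi-c_j}\lambda\Big).
\end{equation}
For a reverse round use the time-reversed path. The map $\mathcal T$ multiplies differences by at most $2Rv^{1/p}$ in the norm $\sup_t\|\nabla u\|_p$, and by at most $\kappa v^{1/q}$ in the norm $\sup_t\|B\|_q$. So its iterates, starting from $(0,(1-t)\e+tS)$, converge to a fixed point $(u,B)$. This is supported in a compact subset of $\inter Q$.

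To see that the fixed point solves \eqref{eq:ind}, put
$$
E(s,t;\zeta)=\int\big(B(t)-B(s)\big)\cdot\zeta-\int_s^t\!\!\int(u\times B)\cdot\curl\zeta
$$
for smooth fields $\zeta$. Let $\delta$ be the supremum of $|E|$ over all $s,t$ and all $\zeta$ with $\|\nabla\zeta\|_\infty\le1$. It is finite, because $B(t)-B(s)$ is divergence-free with compact support and so has mean zero. The phases contribute nothing to $E$. By \eqref{eq:scale}, each cube in each round contributes $\kappa\lambda^3$ times a value of $E$ on the field $\zeta(c_j+\lambda\,\cdot)$, whose gradient is at most $\lambda$. Hence
$$
\delta\le RN\kappa\lambda^4\,\delta=\frac{RN\lambda^2}M\,\delta ,
$$
and $\delta=0$.

(b) Use the same iterates. For each of the five quantities in \eqref{eq:five}, the difference between two consecutive iterates is a sum of rescaled copies of the previous difference, supported in disjoint cubes. Rescaling multiplies their $C^\alpha$ seminorms by $\lambda^{1-\alpha}$ times
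$$
2R,\qquad \ell^{-1},\qquad 4R^2,\qquad 4R^2,\qquad \ell^{-2}
$$
respectively, and summing over the cubes costs at most a factor $2$. So all five converge geometrically in $C_tC^\alpha$. The rest is as in (a).

(c) Now the recipe consists of a first phase, the round, and a second phase. We may assume that their velocities vanish near the ends of their time intervals. Iterating gives at most $N^k$ cubes of level $k$, with side $\lambda^k$ and total volume at most $v^k$. Run the first phase in all cubes of level $k$, for $k=0,1,2,\dots$ in turn. After a single limiting instant $t_*$, run the second phases in the opposite order. Give each phase of level $k$ the duration
$$
t_k=c\max\big((k+1)^{-2},\ \lambda^k/\omega(\lambda^k)\big).
$$
These are summable because $\int_0^1dr/\omega<\infty$, and we choose $c$ to make the total time $1$.

The result is a smooth solution for $t\ne t_*$. A phase of level $k$ changes $B$ by at most $C(\kappa v^{1/q})^k$ in $L^q$, and so does replacing $\kappa^k\e$ by the rescaled $\kappa^kS$ in the cubes of level $k$. Thus $B$ has the same $L^q$ limit from both sides of $t_*$. During a phase of level $k$ we have $\|\nabla u\|_p\le Cv^{k/p}/t_k$, which tends to zero for every $p$. So \eqref{eq:ind} holds across $t_*$. Finally, for points at distance $r$, the concavity of $\omega$ gives
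$$
|u(t,\xi)-u(t,\xi')|\le\frac C{t_k}\min(r,\lambda^k)\le C'\omega(r).\qedhere
$$
\end{proof}

\section{A conveyor in the plane}\label{sec:conveyor}

For $\phi\in\G$, a {\itb copy of $\phi$ of area $1/M$} is a map $k\phi k^{-1}$, extended by the identity, where $k:\overline D\to D$ is an embedding with constant Jacobian $1/M$. We call $k(\overline D)$ its {\itb carrier}. Commutators are written $[a,b]=aba^{-1}b^{-1}$.

We need to displace a fixed disc using only $O(M)$ copies of area $1/M$, whose carriers overlap very little.

\begin{lemma}[Conveyor Lemma]\label{lem:conveyor}
There are a disc $\Delta\subset D$, maps $a,b\in\G$ supported in $\Delta$, and a constant $C$ with the following properties. The map $\phi=[a,b]$ is nontrivial and is conjugate to its inverse. For all large $M$ there are copies $\sigma_1,\dots,\sigma_n$ of $\phi$ of area $1/M$, with $n\le CM$ and with carriers $V_1,\dots,V_n$, such that
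\begin{enumerate}
\item[(i)] $g=\sigma_n\cdots\sigma_1$ satisfies $g(\Delta)\cap\Delta=\emptyset$;
\item[(ii)] each point of $D$ lies in at most $C$ of the $V_j$;
\item[(iii)] for each $w\in\Delta$, at most $C$ indices $j$ have $\sigma_{j-1}\cdots\sigma_1(w)\in V_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is invariant under scaling, so we work in the square $(-4,4)^2$. Let $\Delta$ be a round disc with closure in $(-\frac34,-\frac14)\times(0,1)$. Let $b$ be supported in $\Delta$ and equal to the half-turn on a smaller concentric disc. Let $a\neq1$ be supported in a part of that disc which $b$ displaces. Then $\phi=a\cdot ba^{-1}b^{-1}$ is nontrivial and $b\phi b^{-1}=\phi^{-1}$. Hence the inverse of a copy of $\phi$ is a copy with the same carrier. Fix a closed round disc $U_0$ with $\phi(U_0)\cap U_0=\emptyset$, of area $c$.

\emph{The moving wall.} Let $Z$ be the N-shaped polygonal arc through $(0,0)$, $(0,1)$, $(1,0)$ and $(1,1)$, and let $Z_r$ be its open $r$-neighborhood. For small $r$ this is a disc of area less than $10r$. Put $r=c/(40M)$.

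Join the half-strips $\{y\le0,\ 0\le z\le1\}$ and $\{y\ge1,\ 0\le z\le1\}$ by a narrow band along the diagonal of $Z$, and round the corners. We obtain a smooth strip $\Sigma$ whose middle part, where $-r/2\le y\le1+r/2$, lies in $Z_r$. By Moser's theorem there is an area-preserving diffeomorphism $f:\R\times[0,1]\to\Sigma$ which is the identity up to the middle part and a horizontal translation after it. Since the middle part has area less than $10r$,
$$
f(y,z)=(y,z)\ \text{ for } y\le-r/2,\qquad f(y,z)=(y+d,z)\ \text{ for }y\ge10r,\qquad |d-1|\le10r.
$$

Choose a smooth function $K$ on the plane with $K=z$ outside $Z_r$ and $K\circ f=z$. Let $\Phi_t$ be the Hamiltonian flow of $K$, and let $T_t$ be that of $z$, namely translation by $(t,0)$. Then $\Phi_tf=fT_t$. The map $\psi=T_{-r}\Phi_r$ is the identity outside $Z_{2r}$. Put $\psi_j=T_{-jr}\psi T_{jr}$, so that
\begin{equation}\label{eq:tele}
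\psi_{j-1}\cdots\psi_0=T_{-jr}\Phi_{jr},\qquad\text{and}\qquad
\psi_{j-1}\cdots\psi_0(w)=T_{-jr}f(T_{jr}w)\quad\text{for }w\in\Delta .
\end{equation}
With $m=\lceil1/r\rceil$, it follows that $\psi_{m-1}\cdots\psi_0$ translates $\Delta$ by $(d,0)$, and so displaces it.

\emph{Replacing $\psi$ by copies of $\phi$.} Prolong the last edge of $Z$ up to $(1,3)$, and let $V$ be the $C_0r$-neighborhood of the resulting arc. Choose the constant $C_0$ so large that the parts of $V$ above and below the line $z=2$ each have area greater than that of a carrier. The disc $Z_{3r}$ has area less than $c/M$. So by (M2) there is an embedding $k$ of the square into $V$, with Jacobian $1/M$, such that
$$
\operatorname{supp}\psi\subset k(U_0)\subset\{z<2\}\qquad\text{and}\qquad k(\phi(U_0))\subset\{z>2\}.
$$
Put $\phi'=k\phi k^{-1}$. Then $[\psi,\phi']=(\psi\phi'\psi^{-1})\,\phi'^{-1}$ is a product of two copies of $\phi$ with carriers in $V$. It agrees with $\psi$ on $\{z\le2\}$, because $\phi'\psi^{-1}\phi'^{-1}$ is supported in $\{z>2\}$.

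Conjugating these two copies by $T_{-jr}$, for $j=0,\dots,m-1$, gives $\sigma_1,\dots,\sigma_n$, with $n=2m$. The points in \eqref{eq:tele} stay below $z=2$, so (i) holds. The arc has no horizontal edge, so every horizontal line meets $V$ in a set covered by three intervals of length $O(r)$. This gives (ii). Finally, the point in \eqref{eq:tele} lies in $T_{-jr}V$ exactly when $T_{jr}w\in f^{-1}(V)$. That set lies in a band $|y|\le O(r)$, which gives (iii).
\end{proof}

\section{Reconnection in a box}\label{sec:local}

In this section $\sim$ refers either to H\"older evolutions of a fixed type, or to almost classical evolutions of a fixed type with $q<3$. Our goal is the local form of Theorems~\ref{thm:A} and~\ref{thm:B}.

\begin{proposition}\label{prop:local}
If two braided fields have $h(B)=h(B')$, then $B\sim B'$ by an evolution in $Q$.
\end{proposition}

We shall use flow boxes of the uniform field $\e$ that have the form
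\begin{equation}\label{eq:box}
\iota(x,w)=\big(\tau(kw)+\ell x,\ kw\big),
\end{equation}
where $k$ has constant Jacobian and $\tau$ is a smooth {\itb entry function}. Insert $S_\psi$ in such a box and put $\sigma=k\psi k^{-1}$. A line enters at $(\tau(w),w)$ and leaves a time $\ell$ later at $(\tau(\sigma w)+\ell,\sigma w)$. So the result has
\begin{equation}\label{eq:delay}
\text{holonomy }\sigma\qquad\text{and}\qquad\text{delay }\tau-\tau\circ\sigma,
\end{equation}
whatever the value of $\ell$.

\part{The first reconnection}

Let $\phi$ be as in the Conveyor Lemma. We show that $\e\sim S_\phi$.

We begin with an identity. Let $G$ be any scattering map whose holonomy $g$ displaces $\Delta$, and put $X=[a,G]$. The map $Ga^{-1}G^{-1}$ is supported over $g(\Delta)$, and so commutes with $a$ and $b$. Therefore
\begin{equation}\label{eq:BIP}
\phi=[a,b]=[X,b]=X\cdot bX^{-1}b^{-1}.
\end{equation}

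\emph{The almost classical case.} Take $G=g$. Then \eqref{eq:BIP} expresses $\phi$ as a product of four conjugates of $g^{\pm1}$, and hence of at most $N=4CM$ copies of $\phi$ of area $1/M$. Place the corresponding boxes \eqref{eq:box} one after another, with constant entry functions and $\ell=1/(2N)$. A single round then produces a field with holonomy $\phi$ and no delay, and Lemma~\ref{lem:scatter}(a) completes a recipe for $S_\phi$. Here
$$
\lambda\asymp M^{-2/3},\qquad \kappa\asymp M^{1/3},\qquad v\asymp M^{-1}.
$$
Since $q<3$, Proposition~\ref{prop:self}(c) applies for large $M$.

\emph{The H\"older case.} To make $\kappa$ small we need boxes of much longer duration, and so they must be packed side by side. In what follows, all lengths are bounded independently of $M$.

By (ii) there are smooth functions $0\le\chi_i\le1$, equal to $1$ on $V_i$, with $\sum\chi_i\le C$. Give the box for $\sigma_j$ the entry function
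$$
\tau_j=1+2\sum_{i<j}\chi_i
$$
and any duration at most $1$. For $i<j$ we have $\tau_j\ge\tau_i+2$ on $V_i\cap V_j$. So the boxes are disjoint, and a line leaving the $i$-th box next meets the first later box whose carrier contains its current position $w$. One round therefore creates a braided field of length $L_0=2C+3$ and holonomy $g$. Call its scattering map $G$. Applying $(x,w)\mapsto(x,aw)$ to the boxes gives another round, which creates $aGa^{-1}$.

Some lines pass through very many boxes, so the delay of $G$ may be large. Over $\Delta$, however, it is at most $2C^2$ in absolute value, by (iii) and \eqref{eq:delay}. It follows that $X=a\cdot Ga^{-1}G^{-1}$ and its inverse have delays bounded by $4C^2$. These delays have mean zero. By Lemma~\ref{lem:scatter}(b), both $X$ and $X^{-1}$ come from braided fields of length $L_1=4C^2+1$.

Now start with $\e$ in a box of length $L_0+L_1$, and proceed as follows.
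\begin{enumerate}
\item Create $aGa^{-1}$ by a round.
\item Since $aGa^{-1}=XG$, Lemma~\ref{lem:scatter}(a) gives a smooth phase leading to the field for $G$ followed by the field for $X$.
\item Remove the field for $G$ by a reverse round.
\end{enumerate}
This leaves $X$. In the same way, the identity $G=X^{-1}\cdot aGa^{-1}$ lets us produce $X^{-1}$, and conjugating the whole procedure by $b$ produces $bX^{-1}b^{-1}$. Carry out the procedures for $bX^{-1}b^{-1}$ and for $X$ simultaneously, in two consecutive boxes. By \eqref{eq:BIP} the result has scattering map $\phi$, with no delay.

Rescale the total length $L=2(L_0+L_1)$ to $1$, and apply Lemma~\ref{lem:scatter}(a) once more. We have a recipe for $S_\phi$ with smooth phases, $R=2$, $N=2CM$, and any duration $\ell\le1/L$. Take
\begin{equation}\label{eq:param}
\ell=M^{-\epsilon}\qquad\text{with}\qquad0<\epsilon<(1-\alpha)/6 .
\end{equation}
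Then $\lambda\le M^{-1/3}$, and the quantities $v=2CM^{-\epsilon}$, $\ \lambda^{1-\alpha}\ell^{-2}$ and $RN\lambda^2/M$ all tend to zero as $M\to\infty$. So Proposition~\ref{prop:self}(b) applies for large $M$.

\part{Arbitrary holonomy}

Let $\mathcal N$ be the set of $\psi\in\G$ with $\e\sim S_\psi$. It is closed under products, as we see by working in the two halves of $Q$. It is closed under conjugation, by applying $(x,w)\mapsto(x,kw)$ for $k\in\G$. It is also closed under inverses: $\e$ is smoothly joined to $S_\psi$ followed by $S_{\psi^{-1}}$, and the first half can then be removed. So $\mathcal N$ is a normal subgroup containing the nontrivial commutator $\phi$. By Banyaga's theorem,
\begin{equation}\label{eq:N}
\ker\Cal\subset\mathcal N .
\end{equation}

\part{Arbitrary delay}

The next lemma is a version of an observation of Meisters \cite{Meisters}.

\begin{lemma}\label{lem:diff}
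Every $f\in C_c^\infty(D)$ of mean zero is a finite sum of functions $\tau-\tau\circ\sigma$, with $\tau\in C_c^\infty(D)$ and $\sigma\in\ker\Cal$.
\end{lemma}

\begin{proof}
Let $\Lambda=\frac14\Z^2$, and choose $\chi\in C_c^\infty(D)$ whose $\Lambda$-translates sum to $1$. The $\Lambda$-periodization of $f$ has mean zero. By Fourier series it equals $F-F(\cdot+\nu)$, where $\nu$ is a small Diophantine vector and $F$ is smooth and periodic. Put $\tau_0=\chi F$. Then $f'=f-\tau_0+\tau_0(\cdot+\nu)$ is supported in $D$ and has periodization zero. Hence
$$
f'=\sum_{\mu\in\Lambda}\big(\tau_\mu-\tau_\mu(\cdot-\mu)\big),\qquad\text{where}\qquad\tau_\mu=\chi(\cdot+\mu)f',
$$
and the sum is finite.

So $f$ is a finite sum of terms $\tau-\tau\circ T$, where $T$ is a translation and both functions have compact support in $D$. Cutting off a linear Hamiltonian gives $\sigma\in\G$ equal to $T$ on the support of $\tau\circ T$. Precomposing with a map supported off that set makes $\Cal\sigma=0$. Then $\tau\circ\sigma=\tau\circ T$.
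\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $B$ and $B'$ have holonomies $\psi,\psi'$ and delays $\eta,\eta'$. If $0<m\le\min(1+\eta)$, then the coordinates $F_B$ make $B$ uniform on the region $[0,m]\times\overline D$, whose image lies in $Q$. By \eqref{eq:N}, an evolution can insert $S_\sigma$ into any flow box of this region, for any $\sigma\in\ker\Cal$.

By Lemma~\ref{lem:scatter}(c) we may take $\sigma=\psi^{-1}\psi'$. So we can assume that $\psi=\psi'$.

Next let $|\tau|\le m/8$. Insert $S_\sigma$ in the box \eqref{eq:box} with $k=\mathrm{id}$, entry function $m/4+\tau$ and duration $m/8$. Then insert $S_{\sigma^{-1}}$ in the box $[3m/4,7m/8]\times\overline D$. By \eqref{eq:delay}, this keeps the holonomy and adds $\tau-\tau\circ\sigma$ to the delay.

Write $\eta'-\eta=\sum_i(\tau_i-\tau_i\circ\sigma_i)$ by Lemma~\ref{lem:diff}. Perform the operations for the functions $\tau_i/n$ in turn, and repeat the cycle $n$ times. All the intermediate delays lie within $O(1/n)$ of the segment from $\eta$ to $\eta'$, so for large $n$ a single $m$ serves throughout. We reach the scattering map of $B'$, and Lemma~\ref{lem:scatter}(a) finishes the proof.
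\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

We keep the meaning of $\sim$ from the last section. Let $U$ be $S^3$ or $\inter Q$. In the second case, fields equal $\e$ off a compact set and helicity means $h$.

\part{From boxes to homotopies}

\begin{proposition}\label{prop:global}
Let $B_0$ and $B_1$ be smooth nowhere vanishing divergence-free fields on $U$ with the same helicity. If they are homotopic as nowhere vanishing fields, by a compactly supported homotopy, then $B_0\sim B_1$.
\end{proposition}

\begin{proof}
The condition $\curl A\ne0$ is an open first order differential relation. It is also ample: when one normal derivative of $A$ is varied, the excluded set is empty or a line in $\R^3$. Gromov's theorem gives the parametric and relative $h$-principles for such relations \cite{Gromov,EM}; for this one see also \cite{McDuff}. So there is a smooth path of nowhere vanishing fields $B_s=B_0+\curl A_s$ from $B_0$ to $B_1$, with $A_0=0$ and with all the $A_s$ supported in one compact set.

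Say that $B'$ is a \emph{modification} of $B$ if it is obtained by inserting a braided field in a flow box of $B$. We claim that a finite chain of modifications leads from $B_0$ to $B_1$. Fix $s_0$, and choose finitely many functions $\chi_i$ that sum to $1$ on the support of the $A_s$, each supported in the interior of a flow box of $B_{s_0}$. For $s$ near $s_0$, the fields
$$
B^{(j)}=B_{s_0}+\sum_{i\le j}\curl\big(\chi_i(A_s-A_{s_0})\big)
$$
are $C^\infty$-close to $B_{s_0}$. So $B^{(j-1)}$ has a flow box whose interior contains the support of $\chi_j$. In that box $B^{(j)}$ is close to $\e$, and is therefore braided. The claim follows by compactness of $[0,1]$.

These modifications may change the helicity, so we keep account of the change. For nowhere vanishing $B$ and $c\in\R$, let $B^c$ be obtained by inserting, in some flow box, a suspension that raises the helicity by $c$. Its class under $\sim$ does not depend on the choices. For a fixed box this is Proposition~\ref{prop:local}. If two boxes have interiors that meet, then an insertion in a very small common box is braided in both. Since $U$ is connected, this suffices.

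Now let $B'$ be a modification of $B$ that raises the helicity by $d$. Form $(B')^c$ using a thin slab at the end of the same box. Proposition~\ref{prop:local} then gives $(B')^c\sim B^{c+d}$. Along our chain the numbers $d$ add up to zero, so $B_1\sim B_0$.
\end{proof}

The case $U=S^3$ is Theorem~\ref{thm:B}.

\part{Removing the Hopf invariant}

To prove Theorem~\ref{thm:A}, let $\sim$ refer to H\"older evolutions, and let $B_0$ and $B_1$ have the same helicity. Their homotopy classes as nowhere vanishing fields differ by an element $n\in\pi_3(S^2)$.

By the relative $h$-principle there is a nowhere vanishing divergence-free field $S$ on $Q$, equal to $\e$ near the boundary, whose direction represents $n$. After inserting a suspension we may assume that $h(S)=0$. Inserting $S$ in a flow box of $B_0$ gives a field that is homotopic to $B_1$ and has the same helicity. By Proposition~\ref{prop:global}, it is therefore enough to show that $\e\sim S$.

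Insert $S$ into a single rectangular flow box of $\e$, of flux $1/M$ and of duration $\ell$ as in \eqref{eq:param}. The resulting field $S'$ also represents $n$, and $h(S')=0$. So $S'\sim S$ by Proposition~\ref{prop:global} with $U=\inter Q$. This is a recipe for $S$ with $R=N=1$, and Proposition~\ref{prop:self}(b) applies for large $M$.

This proves the ``if'' part of Theorem~\ref{thm:A}. A H\"older evolution is a $(p,q)$-evolution for every large $q$, so the ``only if'' part follows from Proposition~\ref{prop:cons} below. \qed

\part{Proof of Corollary \ref{cor:D}}

(a) Let $B_1$ be the rotation field about a great circle, multiplied by an invariant cut-off function. Any finite set of its lines is an unlink. Choose a short flow box starting on a meridional hemisphere, which each line crosses at most once. Choose $\psi\in\G$ that is the identity on three small discs and carries them along the pure braid whose closure is the Borromean rings. By composing with a map supported away from the discs, arrange that $\Cal\psi=0$. Inserting $S_\psi$ gives the required field, and Proposition~\ref{prop:local} joins it to $B_1$.

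(b) Apply Theorem~\ref{thm:A} to $B_0$ and $\epsilon B_0$.

(c) Along an almost classical evolution with $q=2$, the function is continuous in time, and it is constant between the finitely many singular times. \qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Regard $S^3$ as the group of unit quaternions, and write vector fields in a left-invariant orthonormal frame.

We first recall why $u$ and $B(0)$ determine a $(p,q)$-evolution. In this frame, \eqref{eq:ind} reads $\partial_tB+u\cdot\nabla B=\mathcal MB$, with a matrix $\mathcal M\in C_tL^p$. Since $1/p+1/q<1$, the commutator lemma of \cite{DL} justifies the chain rule. If $B(0)=0$, it gives
$$
\int\log\big(1+|B(t)|^2/\delta\big)\le2\int_0^t\!\!\int|\mathcal M|
$$
for all $\delta>0$, and hence $B=0$.

\part{Where helicity is conserved}

The following is a commutator estimate of the usual kind; compare \cite{CKS}.

\begin{proposition}\label{prop:cons}
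If $3/p+6/q\le4$, then every $(p,q)$-evolution conserves helicity.
\end{proposition}

\begin{proof}
The hypothesis forces $q>3/2$, so helicity is continuous on $L^q$. Let $\rho_\epsilon\le C\epsilon^{-3}$ be a nonnegative radial mollifier supported within distance $\epsilon$ of $1$, and put $B_\epsilon(\xi)=\int\rho_\epsilon(\xi\xi'^{-1})B(\xi')\,d\xi'$. This is an average of push-forwards of $B$ by isometries, so mollification commutes with curl. It is also self-adjoint. Thus $H_\epsilon=\int\curl^{-1}\!B\cdot B_\epsilon$ tends to $\Hel(B)$, and
$$
\frac{dH_\epsilon}{dt}=2\int(u\times B)\cdot B_\epsilon
=\iint\rho_\epsilon(\xi\xi'^{-1})\,\big(u(\xi)-u(\xi')\big)\cdot\big(B(\xi)\times B(\xi')\big).
$$
Write $d$ for the distance from $\xi$ to $\xi'$. Almost everywhere we have $|u(\xi)-u(\xi')|\le d\,(g(\xi)+g(\xi'))$, where $g$ is a constant multiple of the maximal function of the gradient of $u$, and so is bounded in $L^p$. Hence
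$$
\Big|\frac{dH_\epsilon}{dt}\Big|\le C\iint_{d\le\epsilon}\frac{g(\xi)\,|B(\xi)|\,|B(\xi')|}{d^2}.
$$
Since $1/p+1/q<1$ and $(1/p+1/q)+1/q\le4/3$, the Hardy--Littlewood--Sobolev inequality bounds the same integral over all of $S^3\times S^3$, uniformly in $t$. By dominated convergence, the time integral of the right side tends to zero.
\end{proof}

Together with Theorem~\ref{thm:A}, this proves the first statement of Theorem~\ref{thm:C}.

\part{Where helicity is lost}

Let $3/p+6/q>4$, and let $\sim$ refer to $(p,q)$-evolutions. We show that $\e\sim S_\psi$ for \emph{every} $\psi\in\G$.

Let $M$ be a large integer, and let $\sigma$ be a copy of $\psi$ of area $1/M$. Then $\Cal\sigma=M^{-2}\Cal\psi$, so that $\psi=\sigma^{M^2}\psi_0$ with $\Cal\psi_0=0$. This gives a recipe for $S_\psi$. First join $\e$ to $S_{\psi_0}$ by Proposition~\ref{prop:local}. Then repeat the following $M^2$ times: compress the current suspension into the first half of $Q$ by a smooth phase, and insert one copy of $S_\psi$, with holonomy $\sigma$, in the second half. End with Lemma~\ref{lem:scatter}(a). Here $R=M^2$ and $N=1$, and any duration $\ell\le1/4$ is allowed.

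The inequality $3/p+6/q>4$ says exactly that there is a number $\gamma$ with
$$
\gamma>2p/3\qquad\text{and}\qquad\gamma\,(2-3/q)<1 .
$$
Take $\ell=M^{1-3\gamma}$, so that $\lambda=M^{-\gamma}$. Then
$$
Rv^{1/p}=M^{2-3\gamma/p},\qquad\kappa v^{1/q}=M^{\gamma(2-3/q)-1},\qquad RN\lambda^2/M=M^{1-2\gamma}
$$
all tend to zero, and Proposition~\ref{prop:self}(a) gives $\e\sim S_\psi$.

Consequently $B_0\sim B_0^c$ for every $c$, in the notation of Section~\ref{sec:AB}. Choosing $c=\Hel(B_1)-\Hel(B_0)$, we have $B_0^c\sim B_1$ by Theorem~\ref{thm:A}. This completes the proof of Theorem~\ref{thm:C}. \qed

\end{document}
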